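# Betti numbers of Drinfeld modular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cohomology of Drinfeld modular varieties, with $\ell$-adic or mod $\ell$ coefficients, concentrates in the middle degree as the level grows, with a power saving. We deduce Papikian's conjecture on their number of points over finite fields.

**Contents**

1. Contraction of the cusps
   - 1.1 Preliminaries on the building map
   - 1.2 Uniformization and slopes
   - 1.3 The result
2. Growth of the Betti numbers
   - 2.1 Fixed points on congruence quotients
   - 2.2 Counting vertices
   - 2.3 The result and some applications

## Introduction

Let $\mathfrak p$ be a prime of $\mathbb F_q[T]$, with residue field $\mathbb F_{\mathfrak p}$ of order $q_{\mathfrak p}$, and let $\mathbb F_{\mathfrak p}^{(m)}$ be the extension of degree $m$ of $\mathbb F_{\mathfrak p}$. For $\mathfrak n$ prime to $\mathfrak p$, let $X_{\mathfrak n}$ be the variety over $\mathbb F_{\mathfrak p}$ which classifies Drinfeld modules of rank $r$ with a level $\mathfrak n$ structure, taken up to scalars. It is smooth and affine of dimension $r-1$. Write $h(X_{\mathfrak n})$ for the sum of its compactly supported $\ell$-adic Betti numbers.

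When $r=2$, these curves attain the Drinfeld–Vlăduţ bound [DV]. In [Pa06], Papikian proposed a conjectural extension to higher rank. We take it in the form in which he later proved it for the projective moduli varieties of $\mathcal D$-elliptic sheaves [Pa09, Theorem 1.2]:
$$\lim_{\deg\mathfrak n\to\infty}\frac{\#X_{\mathfrak n}(\mathbb F_{\mathfrak p}^{(r)})}{h(X_{\mathfrak n})}=\frac1r\prod_{i=1}^{r-1}(q_{\mathfrak p}^i-1).\tag{$\star$}$$

The paper [Pa06] contains a theorem of a similar shape, offered as evidence. The hard part of $(\star)$ is the denominator. Laumon [La] computed the alternating sum of the cohomology groups, but an alternating sum bounds $h$ only from below. In the projective case, the upper bound comes from [SS] and the vanishing theorem of Garland and Casselman. To our knowledge, the corresponding bound for Drinfeld modular varieties of rank at least $3$ was not known, nor any such asymptotic with torsion coefficients.

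We prove this bound over every global function field of characteristic $p$. It holds for all sufficiently small congruence subgroups and for coefficients in $\mathbb Q_\ell$ or $\mathbb F_\ell$, uniformly in $\ell\ne p$. The Betti numbers outside the middle degree are smaller than the volume by a power, and the middle one is asymptotic to an explicit multiple of the volume (see 2.3.1).

Two difficulties have to be overcome. First, Garland's theorem, like its extension by Harder [Ha] to non-cocompact groups, needs coefficients of characteristic zero. We use Artin's vanishing theorem instead, and recover the middle Betti number from the Euler characteristic, in the manner of [BBD, 4.5]. This leaves the cohomology at infinity.

Second, the coverings are wildly ramified at infinity, with inertia groups that grow with the level. We avoid compactifications and work on the Bruhat–Tits building. In the first section we show that the very unstable region has no compactly supported cohomology, so that the cohomology at infinity is bounded by the size of one thin shell. In the second section we count the vertices of this shell.

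We end with $(\star)$ and the limit distribution of the Frobenius eigenvalues (see 2.3.4 and 2.3.5). These two applications are proved only for $\mathbb F_q[T]$, because we pass to special fibres by means of the compactification of Fukaya, Kato and Sharifi [FKS].

### Conventions and notation

Let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over $\mathbb F_q$, with function field $F$. Let $\infty$ be a closed point of degree $\delta$, with residue field $k_\infty$ of order $q_\infty=q^\delta$, and put $A=\Gamma(C-\infty,\mathcal O)$. The completion $F_\infty$ carries its normalized absolute value, and $\mathbb C_\infty$ is a completed algebraic closure. For a nonzero ideal $\mathfrak n$ we put $|\mathfrak n|=q^{\deg\mathfrak n}=\#A/\mathfrak n$. We write $\zeta_A(s)=(1-q_\infty^{-s})\zeta_F(s)$.

We fix $r\ge3$, the case of curves being classical, and put $d=r-1$. The letter $\ell$ denotes a prime different from $p$. The letter $c$ denotes positive constants which may change from line to line. These constants, and those implied by $O(\cdot)$, depend only on $A$ and $r$.

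Put $\mathcal G=\mathrm{GL}_r(\widehat A)$ and $G=\mathrm{SL}_r(\widehat A)$, and let $K(\mathfrak n)\subset\mathcal G$ be the principal congruence subgroup. An open subgroup $K\subset\mathcal G$ is *fine* if $\mathbb F_q^\times\subset K\subset\widehat A^\times K(\mathfrak a)$ for some maximal ideal $\mathfrak a$. The first inclusion costs nothing, since $\mathbb F_q^\times$ acts trivially on the moduli spaces. We denote by $M_K$ the Drinfeld modular variety of rank $r$ and level $K$ over $\mathbb C_\infty$ [Dr]. It is affine of pure dimension $d$. We put
$$\operatorname{vol}(K)=\#\mathrm{Pic}(A)\cdot[\mathcal G:K],\qquad n(K)=[G:G\cap K].$$

For a variety $X$ over an algebraically closed field and $\Lambda\in\{\mathbb F_\ell,\mathbb Q_\ell\}$, we put $h_c^j(X,\Lambda)=\dim H^j_c(X,\Lambda)$. We write $h_\partial(X,\Lambda)$ for the total dimension of the cohomology of the cone of $R\Gamma_c(X,\Lambda)\to R\Gamma(X,\Lambda)$. Analytic spaces are those of Berkovich. Over $\mathbb C_\infty$ we identify $\mu_\ell$ with $\mathbb F_\ell$.

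## 1 Contraction of the cusps

### 1.1 Preliminaries on the building map

**Notation 1.1.1.** Put $V=F^r$ and $V_\infty=F_\infty^r$. The building $B$ of $\mathrm{PGL}_r(F_\infty)$ is the space of real-valued ultrametric norms on $V_\infty$, up to scaling [GI]. Every norm has an orthogonal basis, which may be chosen to contain a basis of a given subspace.

Let $x=[\nu]\in B$. For $a>0$, consider the $k_\infty$-vector space $W_a=\{\nu\le a\}/\{\nu<a\}$. We let $a$ run through representatives of those classes of $\mathbb R_{>0}/q_\infty^{\mathbb Z}$ for which $W_a\ne0$. If there are $s$ such classes, then $x$ lies in an open simplex of dimension $s-1$. The spaces $W_a$ do not change along this simplex.

For a finite-dimensional $k_\infty$-vector space $W$, let $Y(W)$ be the variety over $\overline k_\infty$ of injective linear maps $W\to\mathbb G_a$. We put
$$\overline\Omega_x=\Big(\prod_aY(W_a)\Big)\Big/\mathbb G_m .$$
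This is the complement of a hyperplane arrangement in $\mathbb P^d$.

Let $\Omega$ be Drinfeld's space over $\mathbb C_\infty$, whose points are the classes of linear forms $\omega$ with $\omega(v)\ne0$ for all nonzero $v\in V_\infty$. The map
$$\lambda:\Omega\to B,\qquad \omega\mapsto[v\mapsto|\omega(v)|],$$
is continuous, proper and equivariant (see [Dr, §6] and [Be95]). We put $\mathcal F=\bigoplus_jR^j\lambda_*\mathbb F_\ell$, the direct image being taken from the étale site. Its stalk at $x$ is $H^*(\lambda^{-1}(x),\mathbb F_\ell)$ [Be93, 4.3].

The next lemma is the étale form of a description used in [SS] and [dS].

**Lemma 1.1.2.** *Let $x=[\nu]\in B$.*

1. *We have $\mathcal F_x\simeq H^*(\overline\Omega_x,\mathbb F_\ell)$, equivariantly for the stabilizer of $\nu$.*
2. *The algebra $\mathcal F_x$ is generated by the Kummer classes of the functions $\omega(v)/\omega(v')$, and its dimension is at most $c$.*
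3. *The sheaf $\mathcal F$ is constant on every open simplex.*
4. *The Euler characteristic of $\mathcal F_x$ is $\chi_0:=\prod_{i=1}^d(1-q_\infty^i)$ if $x$ is a vertex, and $0$ otherwise.*

*Proof.* 1) Choose an orthogonal basis $(e_{a,i})$ with $\nu(e_{a,i})=a$. A point $\omega$ lies over $x$ exactly when two conditions hold:

- the ratios $|\omega(e_{a,i})|/a$ are all equal;
- for each $a$, the residues of the $\omega(e_{a,i})/\omega(e_{a,1})$ are linearly independent over $k_\infty$.

Hence $\lambda^{-1}(x)$ is an affinoid domain. Extend scalars to an algebraically closed complete field whose value group contains the numbers $a$. This does not change the cohomology [Be93, 7.6]. The affinoid becomes the generic fibre of a smooth formal scheme whose special fibre is the base change of $\overline\Omega_x$. Its nearby cycles are trivial [Be94, §5], which gives the isomorphism. It is equivariant because this formal model is canonical.

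2) The cohomology of the complement of a hyperplane arrangement is generated by the Kummer classes of the ratios of the defining forms. This is Brieskorn's theorem. In étale cohomology it follows from the Gysin sequence, by induction on the number of hyperplanes. Here the defining forms are, up to constants, the reductions of the $\omega(v)$, where $v$ is a nonzero $k_\infty$-linear combination of the $e_{a,i}$ for one value of $a$. Their number is bounded, and the cohomology vanishes above degree $d$.

3) One basis $(e_{a,i})$ serves for all points of an open simplex. By 2), the restriction of $\mathcal F$ to this simplex is a quotient of a constant sheaf of finite rank. Its stalks have constant dimension by 1), so it is constant.

4) At a vertex, the class of $\overline\Omega_x$ in the Grothendieck ring is $\prod_{i=1}^d([\mathbb A^1]-q_\infty^i)$. Elsewhere $\overline\Omega_x$ has a direct factor $\mathbb G_m$. ∎

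**1.1.3 (Shrinking a subspace).** Let $V'\subset V_\infty$ be a subspace. For $x=[\nu]$ and $t\ge0$, define $x_t=[\nu_t]$ by
$$\nu_t(v)=\inf_{w\in V'}\max\big(q^{-t}\nu(w),\,\nu(v-w)\big).$$
If $V_\infty=V'\oplus V''$ is orthogonal for $\nu$, then $\nu_t(v'+v'')=\max(q^{-t}\nu(v'),\nu(v''))$. Thus $t\mapsto x_t$ is a half-line in an apartment, and $(x_t)_{t'}=x_{t+t'}$. The norm $\nu_t$ restricts to $q^{-t}\nu$ on $V'$, and induces the same quotient norm as $\nu$ on $V_\infty/V'$.

For small $t>0$ the points $x_t$ lie in one open simplex, so there is a specialization map $\mathcal F_x\to\mathcal F_{x_t}$. Let $W'_a\subset W_a$ be the subspace defined by $V'$, and put
$$N_x=\prod_a\operatorname{Hom}(W_a/W'_a,W'_a).$$

**Proposition 1.1.4.** *Let $U$ be a finite group of automorphisms of $V_\infty$ of the form $1+f$, where $f:V_\infty/V'\to V'$ has norm at most $1$. Suppose that $U\to N_x$ is surjective. Then, for small $t>0$, specialization induces an isomorphism $\mathcal F_x^U\to\mathcal F_{x_t}$.*

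*Proof.* 1) For small $t>0$, the graded pieces of $\nu_t$ are the nonzero spaces among the $W'_a$ and the $W_a/W'_a$. The group $U$ acts trivially on them, hence on $\mathcal F_{x_t}$. The specialization map is surjective, because the classes of 1.1.2(2) are defined on all of $\Omega$. Since $U$ is a $p$-group, $\mathcal F_x^U\to\mathcal F_{x_t}$ is still surjective.

2) It remains to compare dimensions. We use a classical description of a unipotent quotient (compare [Lu, §2]). Let $W'\subset W$ and $\omega\in Y(W)$. The polynomial
$$e_\omega(z)=z\prod_{0\ne w\in W'}\big(1-z/\omega(w)\big)$$
is $k_\infty$-linear and separable, with kernel $\omega(W')$. Hence
$$Y(W)\to Y(W')\times Y(W/W'),\qquad\omega\mapsto(\omega|_{W'},\,e_\omega\circ\omega),$$
is a torsor under $\operatorname{Hom}(W/W',W')$. It commutes with scaling. Taking the product over $a$, we get an isomorphism of varieties $\overline\Omega_x/N_x\simeq\overline\Omega_{x_t}$. By 1.1.2(1), the spaces $\mathcal F_x^U$ and $\mathcal F_{x_t}$ have the same dimension. ∎

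### 1.2 Uniformization and slopes

**1.2.1.** Let $K$ be fine. By [Dr, §6], $M_K^{\rm an}$ is a finite disjoint union of quotients $\Gamma\backslash\Omega$. Here $\Gamma=\mathrm{GL}_r(F)\cap bKb^{-1}$ for a finite adelic matrix $b$, and $\Gamma$ preserves the projective $A$-module $L=V\cap b\widehat A^r$. Let $Q$ be the corresponding union of the quotients $\Gamma\backslash B$.

The group $\Gamma$ acts properly on $B$. Its determinants lie in $\mathbb F_q^\times$, so it preserves the types of vertices, and the finite stabilizer $\Gamma_x$ of $x=[\nu]$ fixes $\nu$. Thus $Q$ is a CW complex whose cells are the orbits of open simplices. Each vertex lies on at most $c$ cells. We call a vertex or a cell *free* if its stabilizer is $\mathbb F_q^\times$.

**Lemma 1.2.2.** *Every element of $\Gamma_x$ is the product of a scalar in $\mathbb F_q^\times$ and a unipotent element. In particular $\Gamma_x/\mathbb F_q^\times$ is a $p$-group. The group $\Gamma/\mathbb F_q^\times$ acts freely on the geometric points of $\Omega$.*

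*Proof.* An element of $\Gamma_x$ has finite order, so its characteristic polynomial has coefficients in $\mathbb F_q$. Modulo $\mathfrak a$, this polynomial is a power of a linear one. It therefore has a single root, which lies in $\mathbb F_q$. Finally, if a unipotent element $u$ fixes the class of $\omega$, then $\omega$ vanishes on the image of $u-1$, so $u=1$. ∎

**1.2.3.** Consequently $\Omega\to\Gamma\backslash\Omega$ is étale and $M_K$ is smooth. Let $\mathcal K$ be the derived direct image of $\mathbb F_\ell$ under the proper map $M_K^{\rm an}\to Q$ induced by $\lambda$. The comparison theorems [Be93, 7.1 and 7.5] give compatible isomorphisms
$$R\Gamma_c(Q,\mathcal K)\simeq R\Gamma_c(M_K,\mathbb F_\ell),\qquad R\Gamma(Q,\mathcal K)\simeq R\Gamma(M_K,\mathbb F_\ell).$$
Let $\mathcal H$ be the sum of the cohomology sheaves of $\mathcal K$. By 1.2.2 and the Hochschild–Serre spectral sequence, the pullback of $\mathcal H$ to $B$ is the subsheaf of $\mathcal F$ with stalks $\mathcal F_x^{\Gamma_x}$. So $\mathcal H$ is constant, of rank at most $c$, on every cell.

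**1.2.4 (Slopes).** We use reduction theory in the form given by semistability [HN], [Gr]. Fix $L$ and a norm $\nu$. Every subquotient $V'$ of $V$ inherits a lattice $L'$ and a norm. Put
$$\deg V'=\log_q\#(\det L'/Ae)-\log_q\nu(e),\qquad 0\ne e\in\det L'.$$
This does not depend on $e$. If $\nu$ is the norm of an $\mathcal O_\infty$-lattice, then $(L,\nu)$ is a vector bundle on $C$ and this is the usual degree. In general it is the degree of a bundle with a parabolic structure at $\infty$, with real weights.

There is therefore a Harder–Narasimhan filtration. Let $\mu_1\ge\dots\ge\mu_r$ be its slopes, counted with multiplicity. We define the *gaps* and the *height* by
$$\alpha_i(x)=\mu_i-\mu_{i+1}\quad(1\le i\le d),\qquad\operatorname{ht}(x)=\max_i\alpha_i(x).$$

If $\nu\le\nu'\le q^\epsilon\nu$, then passing to $\nu'$ lowers the slope of each subquotient by an amount in $[0,\epsilon]$. It changes the gaps by at most $4r\epsilon$. Hence the $\alpha_i$ are continuous functions on $Q$, and they vary by at most $c_0:=8r\delta$ on a closed cell. Up to twist by powers of $\mathcal O(\infty)$, only finitely many bundles of rank $r$ have bounded gaps. So $(\alpha_1,\dots,\alpha_d):Q\to\mathbb R_{\ge0}^d$ is proper.

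If $\alpha_i(x)>0$, the filtration has a step $V_i(x)$ of dimension $i$. It is the unique subspace of that dimension with maximal degree. Since only finitely many subspaces have degree above a given bound, it is locally constant in $x$.

Apply 1.1.3 to $V_i(x)\otimes F_\infty$. The graded pieces of the filtration stay semistable, and the first $i$ slopes increase by $t$. So the filtration is unchanged, and
$$\alpha_i(x_t)=\alpha_i(x)+t,\qquad\alpha_k(x_t)=\alpha_k(x)\quad(k\ne i).\tag{1.2.4.1}$$
We obtain a continuous $\Gamma$-equivariant semiflow on $\{\alpha_i>0\}$, which descends to $Q$.

Until the end of this section, we fix an ideal $\mathfrak n$ with $G\cap K(\mathfrak n)\subset K$, and we put
$$R=\deg\mathfrak n+2g+3\delta .$$

**Lemma 1.2.5.** *If $\alpha_i(x)\ge R$, then $\Gamma_x$ has a normal subgroup $U$ which satisfies the hypotheses of 1.1.4 for $V_i(x)\otimes F_\infty$. In particular, a vertex of height at least $R$ is not free.*

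*Proof.* Put $L'=L\cap V_i(x)$. Let $\mathcal E$ be the vector bundle given on $\operatorname{Spec}A$ by $\operatorname{Hom}(L/L',L')$, and at $\infty$ by the maps of norm at most $1$. Put $U=1+H^0(C,\mathcal E(-\mathfrak n))$. Its elements have determinant $1$, are congruent to $1$ modulo $\mathfrak n$, and preserve $\nu$. So $U\subset\Gamma_x$, and it is normal because $\Gamma_x$ preserves $L'$.

The fibre of $\mathcal E$ at $\infty$ surjects onto $N_x$, as one sees in an orthogonal basis. It thus suffices to prove $H^1(\mathcal E(-\mathfrak n-\infty))=0$.

Let $\nu_0$ be the norm of the lattice $\{\nu\le1\}$, so that $\nu\le\nu_0\le q^\delta\nu$. It defines bundles $E'$ and $E''$ with generic fibres $V_i(x)$ and $V/V_i(x)$. We have
$$\mu_{\min}(E')\ge\mu_i-\delta,\qquad\mu_{\max}(E'')\le\mu_{i+1}.$$
Moreover $\mathcal Hom(E'',E')(-\infty)$ is a subsheaf of $\mathcal E$ with torsion quotient. By Serre duality, we are reduced to the vanishing of
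$$\operatorname{Hom}\big(E',E''\otimes\Omega^1_C(\mathfrak n+2\infty)\big).$$
This holds because $\mu_{\min}(E')-\mu_{\max}(E'')\ge R-\delta>2g-2+\deg\mathfrak n+2\delta$. ∎

### 1.3 The result

**Proposition 1.3.1.** *Put $Q_{<R}=\{\operatorname{ht}<R\}$. The map $R\Gamma_c(Q_{<R},\mathcal K)\to R\Gamma_c(Q,\mathcal K)$ is an isomorphism.*

*Proof.* The complement of $Q_{<R}$ is stratified by the locally closed sets
$$Z_i=\{\alpha_i\ge R,\ \alpha_k<R\text{ for }k<i\}.$$
We must prove $R\Gamma_c(Z_i,\mathcal H)=0$.

1) Let $x\in B$ lie over $Z_i$. We check that the pullback of $\mathcal H$ to the half-line $t\mapsto x_t$ has no compactly supported cohomology.

Choose $0=t_0<t_1<\cdots$, tending to infinity, such that each $(t_k,t_{k+1})$ maps into one open simplex. Put $y=x_{t_k}$. For small $t>0$ we have $\Gamma_{y_t}=\Gamma_y$: one inclusion holds because the action is proper, the other because the semiflow is equivariant. By 1.2.5 and 1.1.4, the map
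$$\mathcal F_y^{\Gamma_y}\to\mathcal F_{y_t}^{\Gamma_{y_t}}$$
is an isomorphism. So the pullback of $\mathcal H$ is constant on $[t_k,t_{k+1})$. A constant sheaf on a half-open interval has no compactly supported cohomology. The claim follows for each $[0,t_k)$, and then for $[0,\infty)$ by passing to the limit.

2) By (1.2.4.1), the semiflow defines a map $\phi:[0,\infty)\times Z_i\to Z_i$. This map is proper. Indeed, if $\phi(t,x)$ stays in a compact subset of $Z_i$, then $t$ and $\alpha_i(x)$ are bounded, and the other gaps of $x$ stay in compact subsets of their permitted ranges.

The identity of $R\Gamma_c(Z_i,\mathcal H)$ therefore factors through $R\Gamma_c([0,\infty)\times Z_i,\phi^*\mathcal H)$, by pullback and restriction to $t=0$. This last complex vanishes, by step 1) and base change for the projection to $Z_i$. ∎

**Theorem 1.3.2.** *Define the following numbers:*

- *$s_K$ is the number of vertices of $Q$ with height in $[R,R+2c_0]$;*
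- *$t_K$ is the number of non-free vertices of height at most $R+2c_0$;*
- *$f_K$ is the number of free vertices.*

*Then $s_K\le t_K$, and*
$$h_\partial(M_K,\mathbb F_\ell)\le c\,s_K,\qquad|\chi_c(M_K)-\chi_0f_K|\le c\,t_K .$$

*Proof.* The inequality $s_K\le t_K$ and the finiteness of $f_K$ follow from 1.2.5.

1) Let $Q^\circ$ be the union of the open cells having a vertex of height less than $R+c_0$. It is open and contains $Q_{<R}$. Its closure $\overline{Q^\circ}$ is a finite subcomplex. So is $S=\overline{Q^\circ}-Q^\circ$, and the vertices of $S$ have height in $[R+c_0,R+2c_0]$. Hence $\dim H^*(S,\mathcal K)\le c\,s_K$.

2) Consider the maps
$$H^j_c(Q^\circ,\mathcal K)\to H^j_c(Q,\mathcal K)\to H^j(Q,\mathcal K)\to H^j(\overline{Q^\circ},\mathcal K).$$
The kernel of the composite is a quotient of $H^{j-1}(S,\mathcal K)$. The first map is surjective by 1.3.1. So the kernels of the first and second maps both have dimension at most $\dim H^{j-1}(S,\mathcal K)$.

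By Poincaré duality on $M_K$, the cokernel of the second map in degree $j$ is dual to its kernel in degree $2d-j$. This proves the bound for $h_\partial$.

3) Step 2) also shows that $\chi_c(M_K)=\chi_c(Q^\circ,\mathcal K)+O(s_K)$. We compute the latter cell by cell. All free vertices lie in $Q^\circ$. By 1.1.2(4), each of them contributes $\chi_0$, and the other free cells contribute $0$. The vertices of a non-free cell are non-free, so the remaining cells contribute $O(t_K)$. ∎

## 2 Growth of the Betti numbers

### 2.1 Fixed points on congruence quotients

For $\gamma\in\mathcal G$, let $\mathfrak c(\gamma)\subset\widehat A$ be the smallest ideal modulo which $\gamma$ is a scalar. It is invariant under conjugation. We use the same notation locally. For a place $v\ne\infty$, we write $\mathcal O_v$, $\varpi$ and $q_v$ for the completed local ring, a uniformizer and the order of the residue field, and we put $G_v=\mathrm{SL}_r(\mathcal O_v)$.

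Over number fields, estimates like 2.1.2 are proved in [ABB+] and [FL]. We give a proof for $\mathrm{SL}_r$ in characteristic $p$.

**Lemma 2.1.1.** *There is $\eta>0$, depending only on $r$, with the following property. Let $\rho$ be an irreducible smooth complex representation of $G_v$ of exact level $\varpi^e$, with $e\ge1$. If $\gamma\in G_v$ and $\mathfrak c(\gamma)=(\varpi^j)$, then*
$$|\operatorname{tr}\rho(\gamma)|\le c\,q_v^{-\eta(e-3j)}\dim\rho .$$
*Moreover $\dim\rho\ge c^{-1}q_v^{\eta e/2}$.*

*Proof.* We shall take $\eta\le1/6$. For the first assertion we may suppose $3j<e$.

1) Suppose $e=1$, so that $j=0$. Gluck's theorem [Gl] gives $|\chi(\gamma)|\le c\,q_v^{-1/2}\chi(1)$ for every nontrivial irreducible character $\chi$ and every noncentral element $\gamma$ of $\mathrm{SL}_r(\mathbb F_{q_v})$. This is enough.

2) Suppose $e\ge2$, and put $k=\lfloor e/2\rfloor\ge e/3$. The congruence subgroup of level $\varpi^{e-k}$, taken modulo $\varpi^e$, is the abelian group $\mathfrak{sl}_r(\mathcal O_v/\varpi^k)$. Through the trace pairing, its characters are the matrices over $\mathcal O_v/\varpi^k$ modulo scalars. The characters occurring in $\rho$ form the orbit of a matrix $\xi$ which is not scalar modulo $\varpi$, and they have equal multiplicities.

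Only the eigenspaces preserved by $\gamma$ contribute to its trace. Write $\gamma=a+\varpi^j\gamma'$, with $a$ scalar and $\gamma'$ not scalar modulo $\varpi$. Then $|\operatorname{tr}\rho(\gamma)|/\dim\rho$ is at most the measure of the set of $y\in G_v$ such that
$$P(y)=[\gamma',y\xi y^{-1}]\,\gamma^{-1}$$
is scalar modulo $\varpi^{k-j}$.

3) We claim that the reduction of $P$ is not scalar-valued on $\mathrm{SL}_r(\overline{\mathbb F}_q)$. The span of the conjugates of the reduction of $\xi$ is stable under the diagonal torus. For each off-diagonal position, it contains a matrix with a nonzero entry there. So it contains every off-diagonal matrix unit $X$.

If the claim failed, each $[\gamma',X]\gamma^{-1}$ would be a scalar matrix of rank at most $2<r$, hence zero. Then $\gamma'$ would be scalar modulo $\varpi$, a contradiction.

4) The set of step 2) is thus contained in $\{y:\varpi^{k-j}\mid f(y)\}$, where $f$ is a regular function of bounded degree on $\mathrm{SL}_r$ which is nonzero modulo $\varpi$. The group $G_v$ is covered by the Weyl translates of the big cell. On each of them, $f$ becomes, up to a unit, a polynomial of bounded degree in $r^2-1$ variables which is nonzero modulo $\varpi$.

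For such a polynomial, the set $\{|f|\le\epsilon\}$ has measure at most $c\,\epsilon^{\eta_0}$, with $\eta_0>0$ depending only on $r$. In one variable this follows by factoring $f$ over an algebraic closure. The general case follows by induction, applied to a coefficient which is nonzero modulo $\varpi$. Since $k-j\ge(e-3j)/3$, the first assertion follows.

5) The elements with $j\ge e/6$ have measure at most $q_v^{-e/6}$. Since $\int|\operatorname{tr}\rho|^2=1$, we get
$$(\dim\rho)^{-2}\le q_v^{-e/6}+c\,q_v^{-\eta e}.$$
This gives the second assertion. ∎

**Proposition 2.1.2.** *There is $\theta>0$, depending only on $r$, such that every open subgroup $H\subset G$ of index $n$ has the following properties.*

1. *If $\gamma\in G$ and $\mathfrak c(\gamma)$ has finite index, then the proportion of points of $G/H$ fixed by $\gamma$ is at most $c\,|\mathfrak c(\gamma)|\,n^{-\theta}$.*
2. *We have $G\cap K(\mathfrak n)\subset H$ for some $\mathfrak n$ with $\deg\mathfrak n\le c\,(1+\log n)^2$.*

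*Proof.* 1) Let $\rho$ be an irreducible representation of $G$ of exact level $\mathfrak m$. Multiply the bounds of 2.1.1 over the primes dividing $\mathfrak m$. The product of the constants is $O(|\mathfrak m|^{\eta/2})$, so
$$|\operatorname{tr}\rho(\gamma)|\le c\,|\mathfrak c(\gamma)|\,|\mathfrak m|^{-\eta/2}\dim\rho .$$
In $\mathbb C[G/H]$, each irreducible representation has multiplicity at most its dimension. For $D\ge1$, the constituents with $|\mathfrak m|\le D$ therefore have total dimension at most $\sum_{|\mathfrak m|\le D}|\mathfrak m|^{r^2}\le cD^{r^2+1}$. So the number of fixed points of $\gamma$ is at most
$$cD^{r^2+1}+c\,|\mathfrak c(\gamma)|\,D^{-\eta/2}n .$$
Take $D=n^{1/(r^2+2)}$.

2) Let $\mathfrak n$ be the least common multiple of the levels of the constituents of $\mathbb C[G/H]$. By the dimension bound of 2.1.1, each prime power dividing $\mathfrak n$ has degree at most $c(1+\log n)$. It remains to bound the number of these primes.

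For a finite set of places $\Sigma$, put $G_\Sigma=\prod_{v\in\Sigma}G_v$. Starting from the empty set, add a place to $\Sigma$ whenever this enlarges the group $HG_\Sigma$. We reach $HG_\Sigma=G$ with $\#\Sigma\le\log_2n$. In the same way we find $\Sigma'$, disjoint from $\Sigma$, with $\#\Sigma'\le\log_2n$ and $G_v\subset HG_{\Sigma'}$ for all $v\notin\Sigma$.

Let $v\notin\Sigma\cup\Sigma'$ and $x,x'\in G_v$. There are $y\in G_\Sigma$ and $y'\in G_{\Sigma'}$ with $xy\in H$ and $x'y'\in H$. The commutator of these two elements is that of $x$ and $x'$. Since $G_v$ is perfect, $G_v\subset H$, and so $v$ does not divide $\mathfrak n$. ∎

### 2.2 Counting vertices

**Notation 2.2.1.** Let $\mathfrak B$ be the set of isomorphism classes of vector bundles of rank $r$ on $C$ with degree in $[0,r\delta)$. Every vertex of $Q$ defines an element of $\mathfrak B$.

For $E\in\mathfrak B$, a trivialization over $\widehat A$ embeds $\operatorname{Aut}E$ in $\mathcal G$. The vertices above $E$ are then the orbits of $\operatorname{Aut}E$ on $\mathcal G/K$, and the groups $\Gamma_x$ are the stabilizers. We put $w(E)=\mu_1-\mu_r=\sum_i\alpha_i$.

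Up to twist by powers of $\mathcal O(\infty)$, there are finitely many semistable bundles of rank at most $r$. Hence, if $\mathcal E$ is the bundle of homomorphisms between two such bundles,
$$h^0(\mathcal E)\le\max(\deg\mathcal E,0)+c,\qquad h^1(\mathcal E)\le\max(-\deg\mathcal E,0)+c.\tag{2.2.1.1}$$

**Lemma 2.2.2.** *Let $E\in\mathfrak B$.*

1. *At most $c$ elements of $\mathfrak B$ have the same gaps as $E$. At most $c(1+t)^d$ elements satisfy $w\le t$.*
2. *We have $\#\operatorname{Aut}E\le c\,q^{r^2w(E)}$.*
3. *If $u\in\operatorname{Aut}E$ is not scalar, then $|\mathfrak c(u)|\le c\,q^{w(E)}$.*
4. *For $0\le t\le w(E)$, there is a group of unipotent automorphisms of $E$, of order at least $c^{-1}q^t$, whose nontrivial elements satisfy $|\mathfrak c(u)|\le c\,q^t$.*

*Proof.* Let $E_1,\dots,E_s$ be the graded pieces of the Harder–Narasimhan filtration, in decreasing order of slopes.

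1) Once the gaps and the degree are fixed, there are boundedly many choices for the $E_a$. The extension groups have bounded order by (2.2.1.1). The second assertion follows because the gaps lie in $\frac1{r!}\mathbb Z$.

2) Filter $\mathcal End(E)$ and apply (2.2.1.1).

3) The automorphism $u$ preserves the filtration. The pair formed by $\bigoplus E_a|_{\operatorname{Spec}A}$ and the induced automorphism belongs to a finite set of isomorphism classes. If this automorphism is not scalar, then $|\mathfrak c(u)|\le c$.

Otherwise it is some $z\in\mathbb F_q^\times$. Then $u-z$ is nonzero and strictly triangular, so it vanishes modulo $\mathfrak c(u)$. It gives a nonzero map $E\to E(-\mathfrak c(u))$, whence $\deg\mathfrak c(u)\le w(E)$.

4) We may suppose $s\ge2$. Write $\mathcal Hom(E_s,E_1)=\mathcal E(m\infty)$, where $\mathcal E$ belongs to a fixed finite set of bundles, each equipped with a nonzero section $f$. Then $m\delta=w(E)+O(1)$. Put $m'=\min(m,\lfloor t/\delta\rfloor)$. The automorphisms $1+af$, with $a\in H^0(\mathcal O(m'\infty))$, form the required group. ∎

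**Proposition 2.2.3.** *There is $\varepsilon>0$, depending only on $r$, with the following property. Let $K$ be fine, put $n=n(K)$, and choose $\mathfrak n$ by applying 2.1.2(2) to $G\cap K$. Then*
$$t_K\le c\operatorname{vol}(K)\,n^{-\varepsilon},\qquad f_K=r\operatorname{vol}(K)\prod_{i=1}^d\zeta_F(-i)+O\big(\operatorname{vol}(K)\,n^{-\varepsilon}\big).$$

*Proof.* The set $\mathcal G/K$ is a union of $G$-orbits of size $n$, so 2.1.2(1) applies to it. Put $\epsilon=\theta/(r^2+2)$, and define $t$ by $q^t=n^\epsilon$.

1) We check that at most $c\operatorname{vol}(K)\,n^{-\epsilon}$ non-free vertices lie above any given $E$.

a) Suppose $w(E)\ge t$. Apply Burnside's formula to the group of 2.2.2(4). The number of all vertices above $E$ is at most
$$c\,[\mathcal G:K]\,(q^{-t}+q^tn^{-\theta})\le c\operatorname{vol}(K)\,n^{-\epsilon}.$$

b) Suppose $w(E)<t$. By 1.2.2, a point of $\mathcal G/K$ which gives a non-free vertex is fixed by a nontrivial unipotent automorphism of $E$. By parts 2 and 3 of 2.2.2, the number of such points is at most
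$$c\,[\mathcal G:K]\,q^{(r^2+1)t}n^{-\theta}\le c\operatorname{vol}(K)\,n^{-\epsilon}.$$

2) By 2.2.2(1), at most $c(1+\log n)^{2d}$ elements of $\mathfrak B$ have height at most $R+2c_0$. This gives the bound for $t_K$ whenever $\varepsilon\le\epsilon/2$.

3) Give a vertex $x$ the mass $1/[\Gamma_x:\mathbb F_q^\times]$. The vertices above $E$ have total mass $(q-1)[\mathcal G:K]/\#\operatorname{Aut}E$. Siegel's formula [HN] states that, for the bundles of rank $r$ and of any fixed degree,
$$\sum_E\frac1{\#\operatorname{Aut}E}=\frac{\#\mathrm{Pic}^0(C)}{q-1}\prod_{i=1}^d\zeta_F(-i).$$
There are $r\delta$ degrees, and $\#\mathrm{Pic}(A)=\delta\,\#\mathrm{Pic}^0(C)$. So the total mass is $r\operatorname{vol}(K)\prod_i\zeta_F(-i)$.

The free vertices have mass $f_K$. The non-free vertices of height at most $R+2c_0$ have mass at most $t_K$. The others lie above bundles with $w(E)>\deg\mathfrak n$. By parts 1 and 4 of 2.2.2, their mass is at most
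$$c\operatorname{vol}(K)\sum_{w(E)>\deg\mathfrak n}q^{-w(E)}\le c\operatorname{vol}(K)\,|\mathfrak n|^{-1/2}.$$
Since $n\le|\mathfrak n|^{r^2}$, we may take $\varepsilon=\min(\epsilon/2,\,1/(2r^2))$. ∎

For principal levels the shell can be counted more precisely.

**Proposition 2.2.4.** *Let $\mathfrak n$ be a proper nonzero ideal, and suppose $\mathbb F_q^\times K(\mathfrak n)\subset K\subset\widehat A^\times K(\mathfrak n)$. With $R$ defined by this ideal, we have $s_K\le c\operatorname{vol}(K)\,|\mathfrak n|^{-d}$.*

*Proof.* Put $N=\deg\mathfrak n$. For $E\in\mathfrak B$, let $\mathcal N$ be the bundle of endomorphisms which are strictly triangular for the Harder–Narasimhan filtration. An element $1+f$ of $1+H^0(\mathcal N)$ lies in $K$ exactly when $f$ vanishes modulo $\mathfrak n$. Since $K$ is normal in $\mathcal G$, the number of vertices above $E$ is at most
$$[\mathcal G:K]\;q^{\,h^0(\mathcal N(-\mathfrak n))-h^0(\mathcal N)}.$$

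Riemann–Roch gives $h^0(\mathcal N)\ge\sum_{a<b}(\mu_a-\mu_b)-c$. From (2.2.1.1) we get $h^0(\mathcal N(-\mathfrak n))\le\sum_{a<b}\max(\mu_a-\mu_b-N,0)+c$. Hence
$$h^0(\mathcal N)-h^0(\mathcal N(-\mathfrak n))\ge\sum_{a<b}\min(\mu_a-\mu_b,N)-c .$$

Suppose that the height of $E$ is $\alpha_i$ and lies in $[R,R+2c_0]$. The $i(r-i)\ge d$ pairs with $a\le i<b$ each contribute $N$. For $k\ne i$, the pair $(k,k+1)$ contributes at least $\alpha_k-c$. So the number of vertices above $E$ is at most
$$c\operatorname{vol}(K)\,|\mathfrak n|^{-d}\prod_{k\ne i}q^{-\alpha_k}.$$
The gap $\alpha_i$ takes a bounded number of values. We conclude by summing over the other gaps, using 2.2.2(1). ∎

### 2.3 The result and some applications

**Theorem 2.3.1.** *There are $c,\varepsilon>0$, depending only on $A$ and $r$, such that the following holds for every fine subgroup $K$, every prime $\ell\ne p$ and $\Lambda\in\{\mathbb F_\ell,\mathbb Q_\ell\}$.*

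1. *Outside the middle degree,*
$$\sum_{j\ne r-1}h^j_c(M_K,\Lambda)\le h_\partial(M_K,\Lambda)\le c\operatorname{vol}(K)\,n(K)^{-\varepsilon}.$$
2. *In the middle degree,*
$$h^{r-1}_c(M_K,\Lambda)=r\operatorname{vol}(K)\prod_{i=1}^{r-1}|\zeta_A(-i)|\cdot\big(1+O(n(K)^{-\varepsilon})\big).$$
3. *If $K(\mathfrak n)\subset K\subset\widehat A^\times K(\mathfrak n)$ for a proper ideal $\mathfrak n$, then*
$$h_\partial(M_K,\Lambda)\le c\operatorname{vol}(K)\,|\mathfrak n|^{-(r-1)}.$$

*Proof.* The variety $M_K$ is smooth and affine. By Artin's theorem and duality, $H^j=0$ for $j>d$ and $H^j_c=0$ for $j<d$. This gives the first inequality of 1.

The cone of $R\Gamma_c(M_K,\mathbb Z_\ell)\to R\Gamma(M_K,\mathbb Z_\ell)$ is a perfect complex, so $h_\partial(M_K,\mathbb Q_\ell)\le h_\partial(M_K,\mathbb F_\ell)$. The bounds for $h_\partial$ now follow from 1.3.2, 2.2.3 and 2.2.4.

The Euler characteristic is the same for both coefficient fields, and $\chi_0\prod_i\zeta_F(-i)=\prod_i\zeta_A(-i)$. By 1.3.2 and 2.2.3,
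$$\chi_c(M_K)=r\operatorname{vol}(K)\prod_{i=1}^d\zeta_A(-i)+O\big(\operatorname{vol}(K)\,n(K)^{-\varepsilon}\big).$$
The main term has sign $(-1)^d$. Together with 1, this proves 2. ∎

**Corollary 2.3.2.** *The torsion of $H^*_c(M_K,\mathbb Z_\ell)$ is generated by at most $c\operatorname{vol}(K)\,n(K)^{-\varepsilon}$ elements.*

*Proof.* A cyclic torsion summand in degree $j$ contributes to the mod $\ell$ cohomology in degrees $j-1$ and $j$. At least one of these degrees differs from $d$. ∎

**2.3.3 (Special fibres).** From now on $A=\mathbb F_q[T]$. Let $\mathcal M_{\mathfrak n}$ be the moduli scheme over $A[1/\mathfrak n]$ of Drinfeld modules of rank $r$ with full level $\mathfrak n$ structure. By the main theorem of [FKS, §1.3], it is the complement of a relative normal crossing divisor in a smooth proper scheme over $A[1/\mathfrak n]$. Its higher direct images, with and without compact supports, are therefore lisse and commute with base change [SGA4½, Th. finitude, Appendice].

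Automorphisms of a Drinfeld module have order prime to $p$. Arguing on a Tate module as in 1.2.2, one sees that an automorphism which acts by a scalar on the $\mathfrak n$-torsion lies in $\mathbb F_q^\times$. So $(A/\mathfrak n)^\times/\mathbb F_q^\times$ acts freely on $\mathcal M_{\mathfrak n}$. The quotient has fibre $X_{\mathfrak n}$ at $\mathfrak p$. Its fibre over $\mathbb C_\infty$ is $M_K$ with $K=\widehat A^\times K(\mathfrak n)$.

Taking invariants, we see that these two fibres have the same numbers $h^j_c$ and $h_\partial$ with coefficients in $\mathbb Q_\ell$. Here
$$\operatorname{vol}(K)=v_{\mathfrak n}:=\frac{\#\mathrm{GL}_r(A/\mathfrak n)}{\#(A/\mathfrak n)^\times},\qquad n(K)\ge|\mathfrak n|,\qquad\zeta_A(-i)=\frac1{1-q^{i+1}}.$$
Theorem 2.3.1 thus gives
$$h(X_{\mathfrak n})=\frac{r\,v_{\mathfrak n}}{\prod_{i=1}^{r-1}(q^{i+1}-1)}\,\big(1+O(|\mathfrak n|^{-\varepsilon})\big).\tag{2.3.3.1}$$

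**Theorem 2.3.4.** *Put $\kappa=\frac1r\prod_{i=1}^{r-1}(q_{\mathfrak p}^i-1)$ and fix $m\ge1$. As $\deg\mathfrak n\to\infty$ through the ideals prime to $\mathfrak p$,*
$$\frac{\#X_{\mathfrak n}(\mathbb F_{\mathfrak p}^{(m)})}{h(X_{\mathfrak n})}\longrightarrow\begin{cases}\kappa&\text{if }r\mid m,\\0&\text{otherwise.}\end{cases}$$
*In particular $(\star)$ holds.*

*Proof.* The count of points follows the plan of [Pa09]. Write $\tau^{(m)}$ for the Frobenius $z\mapsto z^{q_{\mathfrak p}^m}$.

1) A geometric point with underlying Drinfeld module $\varphi$ is rational over $\mathbb F_{\mathfrak p}^{(m)}$ exactly when $\varphi$ has an endomorphism $\pi=u\tau^{(m)}$, with $u\in\overline{\mathbb F}_{\mathfrak p}^{\times}$, which acts on $\varphi[\mathfrak n]$ by a scalar. Up to isomorphism there are finitely many pairs $(\varphi,\pi)$ with $\pi$ of this form, independently of $\mathfrak n$.

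The condition on $\varphi[\mathfrak n]$ means that $\pi\in A+\mathfrak n\operatorname{End}\varphi$. The $A$-module $\operatorname{End}(\varphi)/A$ is finitely generated and torsion-free. So, for $\deg\mathfrak n$ large, the condition forces $\pi=\varphi_b$ with $b\in A$. Since $\pi$ is purely inseparable, $(b)$ is a power of $\mathfrak p$ and $\varphi$ is supersingular. Comparing degrees gives $|b|^r=q_{\mathfrak p}^m$, so $r\mid m$.

Conversely, suppose that $r\mid m$ and that $\varphi$ is supersingular. For a generator $b$ of $\mathfrak p^{m/r}$, the endomorphism $\varphi_b$ has the form $u\tau^{(m)}$. So all supersingular points are rational.

2) Gekeler's mass formula [Ge] states that, over the isomorphism classes of supersingular modules,
$$\sum_\varphi\frac{q-1}{\#\operatorname{Aut}\varphi}=\prod_{i=1}^{r-1}\frac{q_{\mathfrak p}^i-1}{q^{i+1}-1}.$$
By 2.3.3, $\operatorname{Aut}(\varphi)/\mathbb F_q^\times$ acts freely on the $v_{\mathfrak n}$ level structures modulo scalars. The number of supersingular points is therefore $v_{\mathfrak n}$ times this mass. We conclude by dividing by (2.3.3.1). ∎

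The same estimates give the distribution of the Frobenius eigenvalues. For curves, compare [Se].

**Corollary 2.3.5.** *Fix an embedding $\overline{\mathbb Q}_\ell\to\mathbb C$, and divide the eigenvalues of the geometric Frobenius on $H^{r-1}_c(X_{\mathfrak n}\otimes\overline{\mathbb F}_{\mathfrak p},\mathbb Q_\ell)$ by $q_{\mathfrak p}^{(r-1)/2}$. As $\deg\mathfrak n\to\infty$, they become equidistributed on the unit circle for the measure*
$$\Big(1+2(-1)^{r-1}\kappa\sum_{k\ge1}q_{\mathfrak p}^{-kr(r-1)/2}\cos(kr\vartheta)\Big)\frac{d\vartheta}{2\pi}.$$

*Proof.* By [De, 3.3], the normalized eigenvalues lie in the closed unit disc, and those on the image of $H^d_c\to H^d$ lie on the circle. By 2.3.1 and 2.3.3, the others form a proportion which tends to $0$.

For fixed $m\ge1$, the degrees other than $d$ contribute $o(h(X_{\mathfrak n}))$ to the trace formula. By 2.3.4, the $m$-th moment therefore tends to $(-1)^d\kappa\,q_{\mathfrak p}^{-md/2}$ if $r\mid m$, and to $0$ otherwise. These are the Fourier coefficients of the stated measure. ∎
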